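# Explicit Reed–Solomon codes achieve list-decoding capacity with optimal list size over linear-size fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alrabiah, Guo, Guruswami, Li and Zhang proved that random Reed–Solomon codes over fields of size $O(n)$ approach the generalized Singleton bound. We construct such codes deterministically in polynomial time, over prime fields of size $O(n)$, and they can be list decoded in polynomial time. For list size $L$, a field of size $2^{L+1}n$ suffices for every fixed gap to the bound, which is new even for random evaluation points. The method also gives explicit Reed–Solomon codes with near-optimal list recovery and proximity gaps. The main tool is an algorithmic subspace theorem. In large characteristic, the exponentially many agreement patterns produce only polynomially many obstructions, and these can all be computed.

## 1. Introduction

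For $S\subseteq\mathbb F_q$ with $|S|=n$, the Reed–Solomon code $\mathrm{RS}(S,k)$ consists of the evaluations on $S$ of the polynomials of degree less than $k$. Its rate is $R=k/n$.

A code is *$(\rho,L)$ average-radius list-decodable* if any $L+1$ distinct codewords have average Hamming distance more than $\rho n$ from any word. Every ball of radius $\rho n$ then contains at most $L$ codewords. The generalized Singleton bound [ST] says that, up to rounding, $\rho\le\frac{L}{L+1}(1-R)$. So at constant rate, radius $1-R-\varepsilon$ requires list size $\Omega(1/\varepsilon)$.

One would like a Reed–Solomon code that approaches this bound, has field size $O(n)$, and can be constructed and decoded in polynomial time.

### Previous results

* **Random evaluation points.** Brakensiek, Gopi and Makam [BGM] attained the bound over exponentially large fields. Alrabiah, Guo, Guruswami, Li and Zhang [AGGLZ] attained radius $\frac L{L+1}(1-R-\varepsilon)$ whenever $q\ge n+k\cdot2^{10L/\varepsilon}$, and asked for the best constant in the field size. Their proof is a union bound over exponentially many agreement patterns.
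* **Arbitrary evaluation points.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] showed that Reed–Solomon codes over prime fields can be efficiently list decoded to radius $1-R-\varepsilon$; see also [Jer, HKS]. The list size is $n^{O_\varepsilon(1)}$. Alrabiah, Goyal and Guruswami [AGG1] showed that it is not bounded by a constant in general.
* **Explicit evaluation points.** Alrabiah, Goyal and Guruswami [AGG2] constructed codes with radius $1-R-\varepsilon$ and optimal list size $O((1-R)/\varepsilon)$, together with decoding algorithms. They use extension fields of size $n^{O_\varepsilon(1)}$. See [CGGGRZ] for a concurrent quasipolynomial-time construction and for the earlier constructions over much larger fields.

### New results

**Theorem 1.** Fix $L\ge1$ and $\varepsilon\in(0,1)$. There are $c,C>0$ with the following property. Let $\mathbb F_q$ have characteristic at least $n$, and suppose
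$$2^{L+1}n\le q\le 2^{cn}.$$
A deterministic algorithm running in time $q^C$ finds $S\subseteq\mathbb F_q$ of size $n$ such that, for every $k\le n$, the code $\mathrm{RS}(S,k)$ is
$$\Big(\tfrac{L}{L+1}(1-R-\varepsilon),\,L\Big)\text{ average-radius list-decodable.}$$
The code can be list decoded to this radius in deterministic time $q^C$. A uniformly random $S$ has the same properties with probability at least $1-2^{-cn}$.

Take $L=\lceil1/\varepsilon\rceil$ and let $q$ be the least prime above $2^{L+1}n$. For all large $n$ we obtain, in time $\mathrm{poly}(n)$, Reed–Solomon codes of every rate with
$$\text{radius } 1-R-2\varepsilon,\qquad \text{list size }\lceil 1/\varepsilon\rceil,\qquad q\le 2^{1/\varepsilon+3}\,n .$$
This reduces the field size of explicit constructions from $n^{O_\varepsilon(1)}$ to the optimal order $O_\varepsilon(n)$. It also improves the constant $2^{O(1/\varepsilon^2)}$ of the random construction in [AGGLZ].

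Theorem 1 follows from a more general statement, modelled on subspace designs [GK].

**Definition.** A set $S\subseteq\mathbb F_q$ of size $n$ is *$(\ell,T,\varepsilon)$-generic* if the following holds for every $k$. Let $U\subseteq\mathbb F_q[X]_{<k}$ be a subspace of dimension at most $\ell$. For each $\alpha\in S$, let $U_\alpha\subseteq U$ be a subspace whose elements vanish at $\alpha$. If at most $T$ distinct nonzero subspaces occur among the $U_\alpha$, then
$$\sum_{\alpha\in S}\dim U_\alpha\le (k+\varepsilon n)\dim U. \tag{1}$$

**Theorem 2.** Fix positive integers $\ell,T$ and $\varepsilon\in(0,1)$. There are $c,C>0$ with the following property. Let $\mathbb F_q$ have characteristic at least $n$, let $q\le2^{cn}$, and let $D\subseteq\mathbb F_q$ be any set of size $Tn$. Then an $(\ell,T,\varepsilon)$-generic $n$-subset of $D$ can be found in deterministic time $q^C$. All but a $2^{-cn}$ fraction of the $n$-subsets of $D$ are $(\ell,T,\varepsilon)$-generic.

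Section 5 deduces Theorem 1, and also bounds for list recovery and proximity gaps.

We now state the main tool. Let $\mathbb F$ be a field and $K=\mathbb F(X)$. A *constraint* is a pair $(\alpha,h)$, where $\alpha\in\mathbb F$ and $h$ is a linear form on $\mathbb F^\ell$. A finite set $\mathcal A$ of constraints defines a module
$$E(\mathcal A)=\{F\in\mathbb F[X]^\ell:\ h(F(\alpha))=0\text{ for all }(\alpha,h)\in\mathcal A\}.$$
The degree of a vector is the largest degree of its entries. The *$i$-th minimum* $\lambda_i$ is the least $\lambda$ such that $E(\mathcal A)$ contains $i$ vectors of degree at most $\lambda$ that are independent over $K$.

Suppose $\lambda_{r+1}-\lambda_r\ge\Delta>0$. The vectors of $E(\mathcal A)$ of degree at most $\lambda_r$ then span an $r$-dimensional subspace of $K^\ell$. We call it a *$\Delta$-gap space* of $\mathcal A$.

**Theorem 3 (algorithmic subspace theorem).** Fix $\ell\ge2$, $t\ge1$ and $\gamma\in(0,1]$. Let $\mathcal C$ be a set of constraints over $\mathbb F_q$ that involves at most $N$ points, with at most $t$ constraints at each point. Suppose the characteristic is at least $\gamma N$. In deterministic time $q^{O(1)}$ one can compute a list of subspaces of $K^\ell$ that contains every $\gamma N$-gap space of every subset $\mathcal A\subseteq\mathcal C$.

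Throughout, implied constants depend on the fixed parameters. The exponents in our running times are large, and the results do not cover small characteristic.

### Method and credits

A violation of (1) forces a gap in the minima of the associated module. We show that the resulting gap space must degenerate at unusually many points of $S$. Theorem 3 lists the possible gap spaces for all $S\subseteq D$ at once. It then suffices to choose an $S$ that samples polynomially many known functions accurately.

The proof of Theorem 3 builds on the hidden-derivative interpolation of [BCPZZ], which is related to the jet differentials of complex geometry [Dem]. Interpolation gives a single differential equation, and one equation cannot determine several unknown functions. Our new step is to normalize the minima so that the equation vanishes along the gap space with nearly the largest possible multiplicity. From this we extract a separate scalar equation for each coordinate of the gap space. These equations are solved by Kopparty's method [Kop]. Gap spaces are Harder–Narasimhan subspaces, and play a role like that of the exceptional subspaces in Diophantine approximation [FW].

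## 2. Reduced bases

Every rank-$r$ submodule of $\mathbb F[X]^\ell$ has a *reduced basis* $B_1,\dots,B_r$, meaning that the leading coefficient vectors are linearly independent. Such a basis can be computed in polynomial time [MS]. Order it by degree. Independence of the leading vectors gives
$$\deg\sum_i g_iB_i=\max_i(\deg g_i+\deg B_i).$$
Hence $\deg B_i=\lambda_i$. It also shows that the largest degree of an $r\times r$ minor of $(B_1,\dots,B_r)$ is $\sum_i\lambda_i$.

Suppose $\mathcal A$ involves at most $N$ points. Let $V_\alpha\subseteq\mathbb F^\ell$ be the common kernel of its forms at $\alpha$. The module $E(\mathcal A)$ contains $\prod_\alpha(X-\alpha)\cdot\mathbb F[X]^\ell$, so it has rank $\ell$ and $\lambda_\ell\le N$. By the Chinese remainder theorem,
$$\sum_{i=1}^\ell\lambda_i=\deg\det(B_1,\dots,B_\ell)=\dim_{\mathbb F}\mathbb F[X]^\ell/E(\mathcal A)=\sum_\alpha\operatorname{codim}V_\alpha\le|\mathcal A|. \tag{2}$$

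We also use the following standard fact. If a square polynomial matrix has corank $s$ at $\alpha$, then $(X-\alpha)^s$ divides its determinant.

## 3. Proof of Theorem 3

### 3.1 Counting monomials

Introduce variables $Y_{i,j}$ for $1\le i\le\ell$ and $j\ge0$. We call $i$ the *component* of $Y_{i,j}$ and $j$ its *weight*. The variable stands for the $j$-th Taylor coefficient of the $i$-th entry of a vector. For a monomial $\mathfrak m$, let $\operatorname{wt}\mathfrak m$ be its total weight and $\deg_i\mathfrak m$ its degree in component $i$.

Let $0<\theta<1/(2\ell)$. In this subsection all monomials have total degree $M$. Call $\mathfrak m$ *balanced* if $|\deg_i\mathfrak m-M/\ell|\le\theta M/\ell$ for every $i$. For $1\le s\le\ell$, put
$$m_s=\lfloor(s/\ell-2\theta)M\rfloor .$$
Let $P(W)$ be the number of balanced monomials of weight at most $W$. Let $J_s(W)$ be the number of monomials of weight at most $W+m_s$ that contain none of $Y_{1,0},\dots,Y_{s,0}$.

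**Lemma 4.** For every $\eta>0$ there are integers $M\ge1/\theta$ and $W\ge0$ such that $J_s(W)<\eta P(W)$ for all $s$.

*Proof.* Fix $\kappa>0$ with $\ell e^{-\kappa\theta}<\eta/2$. Put $z=e^{-\kappa/M}$, and give each monomial the mass $z^{\operatorname{wt}\mathfrak m}$. Let $\Sigma_{\rm b}$ and $\Sigma_{\rm u}$ be the total masses of the balanced and unbalanced monomials. We first show that $\Sigma_{\rm u}/\Sigma_{\rm b}\to0$ as $M\to\infty$.

By the generating function for partitions, the monomials with component degrees $(M_1,\dots,M_\ell)$ have total mass $\prod_ia(M_i)$, where
$$a(m)=\prod_{j=1}^m(1-z^j)^{-1}.$$
Put $g=\lfloor\theta M/(4\ell)\rfloor$. In an unbalanced degree vector, two entries differ by more than $4g$. Move $g$ units from the larger entry to the smaller, one at a time. Each move multiplies the mass by $(1-z^m)/(1-z^{m'})$ for some $m,m'$ with $1\le m'\le m-2g$ and $m\le M$. This factor is at least
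$$1+z^{m'}-z^m\ge1+e^{-\kappa}\cdot 2\kappa g/M\ge1+c_0$$
for large $M$, where $c_0>0$ does not depend on $M$. Hence
$$\Sigma_{\rm u}\le(M+1)^\ell(1+c_0)^{-g}(\Sigma_{\rm b}+\Sigma_{\rm u}),$$
which proves the claim.

Now substitute $Y_{i,j}\mapsto Y_{i,j+1}$ for $i\le s$. This is a bijection from all monomials to those that avoid $Y_{1,0},\dots,Y_{s,0}$. It raises the weight of $\mathfrak m$ by $d_s(\mathfrak m)=\sum_{i\le s}\deg_i\mathfrak m$. The difference $d_s(\mathfrak m)-m_s$ is always at least $-M$, and is at least $\theta M$ when $\mathfrak m$ is balanced. Therefore
$$(1-z)\sum_{W\ge0}z^WJ_s(W)\le\sum_{\mathfrak m}z^{\operatorname{wt}\mathfrak m+d_s(\mathfrak m)-m_s}\le e^{-\kappa\theta}\Sigma_{\rm b}+e^\kappa\Sigma_{\rm u}.$$
On the other hand, $(1-z)\sum_Wz^WP(W)=\Sigma_{\rm b}$. For large $M$ it follows that
$$\sum_{W\ge0}z^W\Big(\eta P(W)-\sum_sJ_s(W)\Big)>0 .$$
Some term of this sum is positive. ∎

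For the rest of Section 3, fix
$$\theta=\frac{\gamma}{10\ell^2},\qquad t'=\max(t,\ell),\qquad\eta=\theta2^{-t'},\qquad N'=(\ell+1)N,$$
and take the constants $M,W$ from Lemma 4.

Let $p$ be the characteristic. If $p\le\max(M,W)$, then $N$ is bounded and we can try every $\mathcal A\subseteq\mathcal C$. So assume $p>\max(M,W)$.

Since $N\le q/\gamma$, we may pass to an extension $\mathbb F$ of $\mathbb F_q$ of constant degree in which $|\mathbb F|/N$ exceeds any required constant. Reduced bases remain reduced bases after this extension. At the end we discard the subspaces that are not defined over $\mathbb F_q(X)$.

### 3.2 Normalizing the minima

Choose $\ell N$ points of $\mathbb F$ that do not occur in $\mathcal C$. Let $\mathcal C'$ consist of $\mathcal C$ together with the $\ell$ coordinate forms at each new point. Then $\mathcal C'$ involves at most $N'$ points, with at most $t'$ constraints at each.

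**Lemma 5.** Let $\Gamma$ be an $r$-dimensional $\gamma N$-gap space of some $\mathcal A\subseteq\mathcal C$. Then there is $\mathcal A'\subseteq\mathcal C'$ such that $E(\mathcal A')$ has minima
$$\lambda_1=\dots=\lambda_r=\lambda,\qquad\lambda_{r+1}=\dots=\lambda_\ell=\lambda',\qquad \lambda+\gamma N\le\lambda'\le N,$$
and the first $r$ vectors of a reduced basis of $E(\mathcal A')$ span $\Gamma$.

*Proof.* Let $\lambda$ and $\lambda'$ be the $r$-th and $(r+1)$-st minima of $E(\mathcal A)$.

We first add constraints. Suppose $\deg B_1<\lambda$, and take an unused new point $\beta$. We have $B_1(\beta)\neq0$, since otherwise $B_1/(X-\beta)$ would be a vector of smaller degree in the module. Add a coordinate constraint $(\beta,h)$ with $h(B_1(\beta))\ne0$. The new module has the reduced basis
$$(X-\beta)B_1,\qquad B_i-\frac{h(B_i(\beta))}{h(B_1(\beta))}B_1\quad(i\ge2).$$
The smallest degree has risen by one, the other degrees are unchanged, and the first $r$ vectors still span $\Gamma$. Reorder the basis and repeat. After at most $\ell N$ steps, the first $r$ minima all equal $\lambda$.

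Next we remove constraints. The module vectors of degree less than $\lambda'$ form an $\mathbb F$-space of dimension $r(\lambda'-\lambda)$. So the constraints, viewed as functionals on $\mathbb F[X]^\ell_{<\lambda'}$, have rank $r\lambda+(\ell-r)\lambda'$. Let $\mathcal A'$ be a subset of them that is a basis of their span.

Passing to $\mathcal A'$ does not change the module vectors of degree less than $\lambda'$. Thus the first $r$ minima and the space $\Gamma$ are unchanged, and the other minima are at least $\lambda'$. By (2), the minima sum to at most $|\mathcal A'|=r\lambda+(\ell-r)\lambda'$. So the other minima all equal $\lambda'$. ∎

### 3.3 One interpolating polynomial for all subsets

Write $Y_j=(Y_{1,j},\dots,Y_{\ell,j})$. For $\alpha\in\mathbb F$ and a subspace $V\subseteq\mathbb F^\ell$ of codimension $s\ge1$, let $I_{\alpha,V}\subseteq\mathbb F[X][Y]$ be the ideal generated by
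$$(X-\alpha)^{m_s}\qquad\text{and}\qquad\sum_{0\le j<m_s}(\alpha-X)^j\,h(Y_j)\quad(h\in V^\perp).$$
The second family expresses the condition $F(\alpha)\in V$ through the Taylor expansion of $F$ at $X$.

Call $(\alpha,V)$ *relevant* if $V\neq\mathbb F^\ell$ is the common kernel of some set of forms of $\mathcal C'$ at $\alpha$. There are at most $2^{t'}N'$ relevant pairs.

**Lemma 6.** One can compute in polynomial time a nonzero $Q\in\mathbb F[X][Y]$ such that:

1. every $Y$-monomial of $Q$ is balanced, has degree $M$, and has weight at most $W$;
2. $\deg_XQ\le\theta MN'$;
3. $Q\in I_{\alpha,V}$ for every relevant pair $(\alpha,V)$.

*Proof.* The first two conditions define an $\mathbb F$-space of dimension greater than $\theta MN'P(W)$. We bound the dimension of its image modulo one ideal $I_{\alpha,V}$.

Applying the same change of basis of $\mathbb F^\ell$ to every $Y_j$ preserves degree and weight. These are the only properties of the monomials that the bound will use. So we may assume that $V$ is defined by the vanishing of the first $s$ coordinates. Modulo $I_{\alpha,V}$ we can then substitute
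$$Y_{i,0}\mapsto-\sum_{1\le j<m_s}(\alpha-X)^jY_{i,j}\qquad(i\le s).$$
This preserves the degree in $Y$. Each increase of $j$ in the weight comes with a factor $(X-\alpha)^j$.

The image is therefore spanned by the terms $(X-\alpha)^e\mathfrak m$ with $e<m_s$ and $\mathfrak m$ counted by $J_s(W)$. Its dimension is at most $m_sJ_s(W)\le M\eta P(W)$. So the third condition imposes at most
$$2^{t'}N'M\eta P(W)=\theta MN'P(W)$$
linear equations, and a nonzero solution exists. ∎

Note that $Q$ does not depend on $\mathcal A$, and involves only the variables $Y_j$ with $j\le W$.

### 3.4 Vanishing with high multiplicity

For $u\in K$, write $u(X+Z)=\sum_ju^{(j)}Z^j\in K[[Z]]$. Identify a point $(Y_0,\dots,Y_W)$ of $K^{\ell(W+1)}$ with the truncated series
$$Y(Z)=\sum_jY_jZ^j \bmod Z^{W+1}.$$

Take $\Gamma$ and $\mathcal A'$ as in Lemma 5, and let $B_1,\dots,B_\ell$ be a reduced basis of $E(\mathcal A')$. Let $\widehat\Gamma\subseteq K^{\ell(W+1)}$ be the linear space of truncated series
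$$\sum_{i\le r}g_i(Z)B_i(X+Z),\qquad g_i\in K[[Z]].$$

**Lemma 7.** Every partial derivative of $Q$ in the $Y$-variables of order at most
$$\sigma=M\Big(\frac{\ell-r-1}{\ell}+\theta\Big)$$
vanishes on $\widehat\Gamma$.

*Proof.* Let $g_i(Z)=\sum_jg_{i,j}Z^j$, where the $g_{i,j}$ are indeterminates. Define an $\mathbb F[X]$-algebra homomorphism $\phi$ by
$$\sum_j\phi(Y_j)Z^j=\sum_{i=1}^\ell g_i(Z)B_i(X+Z).$$
On the variables with $j\le W$, this is an invertible $K$-linear change of variables. Indeed, it is block triangular with diagonal blocks $(B_1,\dots,B_\ell)$. In the new variables, $\widehat\Gamma$ is defined by $g_{i,j}=0$ for $i>r$.

Let $\alpha$ be a point at which the kernel $V_\alpha$ of $\mathcal A'$ has codimension $s(\alpha)\ge1$, and let $h\in V_\alpha^\perp$. Setting $Z=\alpha-X$ gives, modulo $(X-\alpha)^{m_{s(\alpha)}}$,
$$\sum_{j<m_{s(\alpha)}}(\alpha-X)^jh(\phi(Y_j))\equiv\sum_ig_i(\alpha-X)\,h(B_i(\alpha))=0 .$$
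Since $Q\in I_{\alpha,V_\alpha}$, it follows that $(X-\alpha)^{m_{s(\alpha)}}$ divides $\phi(Q)$.

Consider a $g$-monomial that has a nonzero coefficient in $\phi(Q)$. Let $d$ be its degree in the variables $g_{i,j}$ with $i>r$. The coefficient is a polynomial in $X$ of degree at most
$$\theta MN'+(M-d)\lambda+d\lambda'.$$
Since $m_s\ge(s/\ell-3\theta)M$, equation (2) shows that its number of zeros, counted with multiplicity, is at least
$$\sum_\alpha m_{s(\alpha)}\ge\frac M\ell\big(r\lambda+(\ell-r)\lambda'\big)-3\theta MN'.$$
Comparing these two bounds gives
$$d\ge M\Big(\frac{\ell-r}{\ell}-\frac{4\theta N'}{\lambda'-\lambda}\Big)\ge M\Big(\frac{\ell-r}\ell-\frac{4\theta(\ell+1)}\gamma\Big)>\sigma .$$
The last inequality holds because $\theta+4\theta(\ell+1)/\gamma\le(4\ell+5)/(10\ell^2)<1/\ell$. Thus $Q$ vanishes to order greater than $\sigma$ along $\widehat\Gamma$. ∎

### 3.5 Extracting scalar equations

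Choose an $r$-element set $I\subseteq\{1,\dots,\ell\}$ of coordinates over which $\Gamma$ is a graph:
$$\Gamma=\Big\{y\in K^\ell:\ y_b=\sum_{a\in I}u_{ba}y_a\ \text{ for all }b\notin I\Big\}.$$
By Cramer's rule, each $u_{ba}$ is a ratio of polynomials of degree at most $\ell N$. Write $y_i(Z)=\sum_{j\le W}Y_{i,j}Z^j$. On $\widehat\Gamma$, the series $y_a(Z)$ for $a\in I$ are arbitrary, and
$$y_b(Z)\equiv\sum_{a\in I}u_{ba}(X+Z)\,y_a(Z)\pmod{Z^{W+1}}\qquad(b\notin I). \tag{3}$$

**Lemma 8.** From $Q$, $I$, $a\in I$ and $b\notin I$ alone, one can compute a nonzero $A\in\mathbb F[X][\omega_0,\dots,\omega_W]$ such that
$$A\big(X,u_{ba}^{(0)},\dots,u_{ba}^{(W)}\big)=0$$
for every $\Gamma$ as above that is a graph over $I$. It has degree at most $M$ in the $\omega$-variables and degree $O(N)$ in $X$.

*Proof.* We extract a coefficient three times.

First, view $Q$ as a polynomial in the variables of the $\ell-r-1$ components outside $I\cup\{b\}$. Its monomials are balanced, so its degree in these variables is at most $\sigma$. Let $Q_1\ne0$ be the coefficient of a monomial of *largest* degree. Since $p>M$, the polynomial $Q_1$ is a nonzero scalar multiple of a partial derivative of $Q$ of order at most $\sigma$. By Lemma 7, $Q_1$ becomes identically zero under the substitution (3).

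Second, view $Q_1$ as a polynomial in the variables of the components in $I\setminus\{a\}$. Let $Q_2(y_a,y_b)\neq0$ be the coefficient of a monomial $\mathfrak m$ of *smallest* degree. The substitution (3) replaces $y_b$ by $u_{ba}(X+Z)y_a$ plus terms linear in these variables. Those terms contribute only to monomials of degree greater than $\deg\mathfrak m$. Taking the coefficient of $\mathfrak m$ therefore gives
$$Q_2\big(y_a,\ u_{ba}(X+Z)\,y_a\big)=0\quad\text{identically in }y_a.$$
Here products of series are truncated modulo $Z^{W+1}$.

Third, let $\omega(Z)=\sum_{j\le W}\omega_jZ^j$ have indeterminate coefficients. The polynomial $Q_2(y_a,\omega y_a)$ is nonzero, because substituting $\omega=y_b/y_a$ recovers $Q_2$. Let $A$ be any nonzero coefficient of it as a polynomial in $Y_{a,0},\dots,Y_{a,W}$. The last display says that $A$ vanishes at $\omega_j=u_{ba}^{(j)}$. The degree bounds are inherited from $Q$. ∎

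### 3.6 Solving the scalar equations

The next lemma adapts the power series method of [Kop] to rational functions.

**Lemma 9.** Given $A$ as in Lemma 8, one can compute in time $|\mathbb F|^{O(1)}$ a list that contains every solution $u\in K$ of $A(X,u^{(0)},\dots,u^{(W)})=0$ whose numerator and denominator have degree at most $\ell N$.

*Proof.* Fix a solution $u$. Since $A$ is nonzero and vanishes at $u$, it involves some $\omega$-variable. Let $\omega_d$ be the last one it involves. Then $\partial A/\partial\omega_d\ne0$, since $p>M$. If this derivative also vanishes at $u$, replace $A$ by it and repeat.

After at most $M$ steps we reach a polynomial $A^*$, with last variable $\omega_d$, that vanishes at $u$ while $\partial A^*/\partial\omega_d$ does not. The sequence of polynomials does not depend on $u$, so there are at most $M$ possibilities for $A^*$.

Evaluated at $u$, the derivative $\partial A^*/\partial\omega_d$ is a nonzero rational function of degree $O(N)$. As $\mathbb F$ is large enough, there is $x_0\in\mathbb F$ at which $u$ is regular and this function has a value $s_0\ne0$. Expand $u=\sum_ia_i(X-x_0)^i$, so that
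$$u^{(j)}=\sum_i\binom ija_i(X-x_0)^{i-j}.$$
For $i>d$, the coefficient of $(X-x_0)^{i-d}$ in the equation $A^*=0$ reads
$$s_0\binom id a_i+(\text{an expression in }x_0,a_0,\dots,a_{i-1})=0 .$$
The value $s_0$ is determined by $x_0,a_0,\dots,a_d$. So this equation determines $a_i$ unless $p$ divides $\binom id$, which happens exactly when $(i\bmod p)<d$. Since $p\ge\gamma N$, there are only $O(1)$ such indices $i\le2\ell N$.

Try all choices of $A^*$, of $x_0$, of $a_0,\dots,a_d$, and of these exceptional coefficients. For each choice with $s_0\neq0$, compute $a_0,\dots,a_{2\ell N}$ by truncated power series arithmetic. These coefficients determine $u$, which is recovered by linear algebra (Padé approximation). ∎

**Proof of Theorem 3.** Compute $Q$. For each nonempty proper subset $I\subset\{1,\dots,\ell\}$, each $a\in I$ and each $b\notin I$, use Lemmas 8 and 9 to list the candidates for $u_{ba}$. Output the graphs defined by all combinations of candidates. There are $q^{O(1)}$ of them, and by Lemmas 5 and 8 they include every required gap space. ∎

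## 4. Choosing the evaluation points

For a function $w$ on $D$ and a set $S\subseteq D$, write $w(S)=\sum_{\alpha\in S}w(\alpha)$.

**Proposition 10.** In the setting of Theorem 2, one can compute in time $q^{O(1)}$ a family $\mathcal W$ of functions $D\to\{0,\dots,\ell\}$ such that an $n$-subset $S\subseteq D$ is $(\ell,T,\varepsilon)$-generic whenever
$$w(S)<\frac{w(D)}T+\frac{\varepsilon n}{2\ell}\qquad\text{for all }w\in\mathcal W. \tag{4}$$

*Proof.* **The family.** Run through all $d$ with $2\le d\le\ell$, and all tuples $(H_1,\dots,H_T)$ of $d\times d$ matrices over $\mathbb F_q$. For each tuple, let $\mathcal C$ consist of the pairs $(\alpha,h)$ with $\alpha\in D$ and $h$ a row of some $H_j$. Apply Theorem 3 to $\mathcal C$, with $N=Tn$ and $\gamma=\varepsilon/(\ell T)$.

For each listed subspace $\Gamma$, say of dimension $r$, compute a $d\times r$ matrix $G$ whose columns are a reduced basis of $\Gamma\cap\mathbb F_q[X]^d$. Let $\operatorname{ht}\Gamma$ be the sum of its column degrees. The matrix $G(\alpha)$ has rank $r$ for every $\alpha\in\mathbb F_q$. Otherwise $G(\alpha)v=0$ for some nonzero $v\in\mathbb F_q^r$, and $Gv/(X-\alpha)$ would be a polynomial vector in $\Gamma$ outside the $\mathbb F_q[X]$-span of the columns.

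Put in $\mathcal W$ the function
$$w(\alpha)=\max_{1\le j\le T}\Big(\operatorname{rank}_K(H_jG)-\operatorname{rank}\big(H_jG(\alpha)\big)\Big).$$
For each $j$, take a largest nonzero minor of $H_jG$. It has degree at most $\operatorname{ht}\Gamma$, and its order of vanishing at $\alpha$ is at least the drop in rank there. Summing over $j$ gives
$$w(D)\le T\cdot\operatorname{ht}\Gamma. \tag{5}$$

**A violation gives a gap.** Suppose that $U$ and $(U_\alpha)_{\alpha\in S}$ violate (1). Replace $U$ by a nonzero subspace $U'$ that maximizes $\sum_\alpha\dim(U_\alpha\cap U')/\dim U'$, and replace each $U_\alpha$ by $U_\alpha\cap U'$. Call this maximum $\mu$, and put $d=\dim U$. Then $\mu>k+\varepsilon n$, and
$$\sum_{\alpha\in S}\dim U_\alpha=\mu d,\qquad\sum_{\alpha\in S}\dim(U_\alpha\cap U')\le\mu\dim U'\quad\text{for all }U'\subseteq U. \tag{6}$$

Choose a basis $f_1,\dots,f_d$ of $U$, and identify $\sum_ih_if_i$ with the linear form $(h_1,\dots,h_d)$ on $\mathbb F_q^d$. Represent each $U_\alpha$ as the row space of a $d\times d$ matrix $H(\alpha)$, using the same matrix for equal subspaces. The nonzero $H(\alpha)$ all belong to one of the tuples $(H_1,\dots,H_T)$ above.

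Let $\mathcal A$ consist of the constraints $H(\alpha)F(\alpha)=0$ for those $\alpha\in S$ with $H(\alpha)\neq0$. The vector $(f_1,\dots,f_d)$ lies in $E(\mathcal A)$, so $\lambda_1<k$. By (2) and (6), the minima have average $\mu>k+\varepsilon n$. Hence $d\ge2$, and
$$\lambda_{r+1}-\lambda_r\ge\varepsilon n/\ell=\gamma N$$
for some $r$. The corresponding gap space $\Gamma$ was listed. Let $G$ and $w$ be its matrix and its function. The last $d-r$ minima each exceed the first $r$ by at least $\varepsilon n/\ell$, so
$$\sum_{i\le r}\lambda_i\le r\mu-\frac{r(d-r)}d\cdot\frac{\varepsilon n}\ell\le r\mu-\frac{\varepsilon n}{2\ell}. \tag{7}$$

**The gap forces (4) to fail.** Let $U'\subseteq U$ be the annihilator of the column space of $G(0)$. It has dimension $d-r$. By (6),
$$\sum_{\alpha\in S}\operatorname{rank}_K(H(\alpha)G)\ge\sum_{\alpha\in S}\operatorname{rank}\big(H(\alpha)G(0)\big)=\sum_{\alpha\in S}\big(\dim U_\alpha-\dim(U_\alpha\cap U')\big)\ge r\mu. \tag{8}$$

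Write the first $r$ vectors of a reduced basis of $E(\mathcal A)$ as $(B_1,\dots,B_r)=G\Theta$, where $\Theta$ is a nonsingular $r\times r$ polynomial matrix. Comparing the degrees of the $r\times r$ minors gives
$$\sum_{i\le r}\lambda_i=\operatorname{ht}\Gamma+\deg\det\Theta .$$
For $\alpha\in S$ we have $H(\alpha)G(\alpha)\Theta(\alpha)=0$. So the corank of $\Theta(\alpha)$ is at least
$$\operatorname{rank}\big(H(\alpha)G(\alpha)\big)\ge\operatorname{rank}_K(H(\alpha)G)-w(\alpha).$$
Summing over $S$ and using (8), we obtain
$$\sum_{i\le r}\lambda_i\ge\operatorname{ht}\Gamma+r\mu-w(S).$$
Together with (7) and (5), this gives
$$w(S)\ge\operatorname{ht}\Gamma+\frac{\varepsilon n}{2\ell}\ge\frac{w(D)}T+\frac{\varepsilon n}{2\ell}.$$
So (4) fails. ∎

**Proof of Theorem 2.** Put $\xi=\varepsilon/\ell^3$ and $\nu=\varepsilon^2n/(8\ell^4)$. We have $|\mathcal W|\le q^{O(1)}$ and $q\le2^{cn}$, so $|\mathcal W|\le e^\nu$ if $c$ is small enough. Define
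$$\Phi(S)=\sum_{w\in\mathcal W}\exp\big(\xi\,(w(S)-w(D)/T)\big).$$
If (4) fails, then $\Phi(S)\ge e^{4\nu}$.

Split $D$ into $n$ blocks of size $T$, and form $S$ by choosing one point uniformly and independently from each block. By Hoeffding's lemma [Hoe],
$$\mathbb E\,\Phi\le|\mathcal W|\,e^{\xi^2\ell^2n/8}\le e^{2\nu}.$$
The conditional expectation of each summand is a product over the blocks, so it can be computed efficiently. Fix the choices one block at a time without increasing the conditional expectation of $\Phi$. The slack between $e^{2\nu}$ and $e^{4\nu}$ absorbs rounding errors. The resulting set satisfies (4).

The same bound on $\mathbb E\,\Phi$ holds for a uniformly random $n$-subset of $D$ [Hoe, Theorem 4]. By Markov's inequality, such a subset fails (4) with probability at most $e^{-2\nu}$. ∎

## 5. Consequences for codes

The deductions from (1) in this section adapt known arguments for subspace-design codes. We give them in full because we must check that each uses only boundedly many distinct subspaces $U_\alpha$.

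### 5.1 List decoding

The following argument is due to Chen and Zhang [CZ].

**Lemma 11.** Let $S$ be $(L,2^{L+1},\varepsilon)$-generic. Let $f_0,\dots,f_j$ be distinct polynomials of degree less than $k$, where $j\le L$. For every $y\in\mathbb F_q^S$,
$$\sum_{i=0}^j|\{\alpha\in S:f_i(\alpha)=y_\alpha\}|\le n+j(k+\varepsilon n).$$

*Proof.* Put $e_\alpha=\{f_i:f_i(\alpha)=y_\alpha\}$, and write $x_+=\max(x,0)$. It suffices to show that
$$\sum_\alpha(|e_\alpha|-1)_+\le j(k+\varepsilon n).$$
We use induction on $j$. The case $j=0$ is trivial.

Let $U$ be the span of the differences of the $f_i$, and let $d=\dim U\ge1$. Let $U_\alpha$ be the span of the differences within $e_\alpha$. At most $2^{L+1}$ such subspaces occur.

Choose affinely independent $g_0,\dots,g_d$ among the $f_i$. Put each $f_i$ in the part $\Pi_s$, where $s$ is least such that $f_i$ lies in the affine span of $g_0,\dots,g_s$. This gives $d+1$ nonempty parts, and elements taken from distinct parts are affinely independent. Hence $e_\alpha$ meets at most $\dim U_\alpha+1$ parts, and
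$$(|e_\alpha|-1)_+\le\dim U_\alpha+\sum_s(|e_\alpha\cap\Pi_s|-1)_+.$$
Sum over $\alpha$. Apply (1) to the first term and the induction hypothesis to each part. The total is at most
$$(k+\varepsilon n)\Big(d+\sum_s(|\Pi_s|-1)\Big)=j(k+\varepsilon n).\qquad∎$$

**Proof of Theorem 1.** Apply Theorem 2 with parameters $(L,2^{L+1},\varepsilon/2)$ to any $D\subseteq\mathbb F_q$ of size $2^{L+1}n$. By Lemma 11, any $L+1$ distinct codewords have total distance at least $L(n-k-\varepsilon n/2)$ from any word. This gives the stated list-decodability. A uniformly random $n$-subset of $\mathbb F_q$ is a uniformly random $n$-subset of a uniformly random $D$, so the assertion about random $S$ follows as well.

Over prime fields, efficient decoding is known from [BCPZZ, HKS]. It also follows from Theorem 3, as we now show. Let $y$ be the received word. Choose $k$ points $\beta$ outside $S$, and put $g=\prod_\beta(X-\beta)$. On pairs $(F_1,F_2)$, consider the constraints
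$$F_1(\beta)=0\ \text{ for each }\beta,\qquad y_\alpha F_1(\alpha)=g(\alpha)F_2(\alpha)\ \text{ for }\alpha\in S.$$
Suppose $\deg f<k$ and $f$ agrees with $y$ on a set $A$ of size at least $k+\varepsilon n$. Keep the constraints at the points $\beta$ and at the points of $A$. The resulting module contains $(g,f)$, so $\lambda_1\le k$. By (2), $\lambda_2=k+|A|-\lambda_1\ge k+\varepsilon n$. Thus $(g,f)$ spans an $\varepsilon n$-gap space. Theorem 3 lists this space, and we can read off $f$. ∎

### 5.2 List recovery

**Corollary 12.** Fix $b\ge1$ and $\gamma\in(0,1)$, and put $\ell=\lfloor(eb)^{2/\gamma}\rfloor+1$. Let $S$ be $(\ell,\ell^\ell,\gamma/2)$-generic, and suppose $a=R+\gamma\le1$. Given a set of at most $b$ allowed values at each point of $S$, at most $(eb/a)^{2a/\gamma}$ codewords of $\mathrm{RS}(S,k)$ take an allowed value at $an$ or more points.

This is the bound proved for random Reed–Solomon codes in [BCDZ], whose argument we follow. By Theorem 2 it now holds for explicit codes over prime fields of size $O(n)$.

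*Proof.* We use the discrete entropic Brascamp–Lieb inequality, as stated and proved in [BCDZ]. Let $\pi_\alpha$ be linear maps on a finite-dimensional $\mathbb F_q$-space $U$, and let $s_\alpha\ge0$. If $\dim U'\le\sum_\alpha s_\alpha\dim\pi_\alpha(U')$ for all subspaces $U'\subseteq U$, then every random $f\in U$ has entropy $\mathrm H(f)\le\sum_\alpha s_\alpha\mathrm H(\pi_\alpha f)$.

Suppose there are $\Lambda=\lfloor(eb/a)^{2a/\gamma}\rfloor+1$ such polynomials. Note that $\Lambda\le\ell$. Let $U$ be their span, and let $f$ be uniformly distributed among them. Let $U_\alpha$ be spanned by the differences of those pairs that agree at $\alpha$. It is determined by a partition of the list, so at most $\ell^\ell$ subspaces occur.

Let $\pi_\alpha:U\to U/U_\alpha$ be the quotient map. Then $\mathrm H(\pi_\alpha f)=\mathrm H(f(\alpha))$. Applying (1) to the subspaces of $U$ shows that we may take $s_\alpha=1/((1-R-\gamma/2)n)$.

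Let $a'\ge a$ be the probability, over $f$ and a uniform $\alpha\in S$, that $f(\alpha)$ is allowed. Conditioning on this event gives
$$(1-R-\gamma/2)\log\Lambda\le\frac1n\sum_\alpha\mathrm H(f(\alpha))\le a'\log\frac{eb}{a'}+(1-a')\log\Lambda .$$
Therefore
$$\log\Lambda\le\frac{a'}{a'-R-\gamma/2}\log\frac{eb}{a'}\le\frac{2a}\gamma\log\frac{eb}a,$$
which contradicts the choice of $\Lambda$. ∎

### 5.3 Proximity gaps

Fix $\gamma\in(0,1)$ and words $u_0,u_1\in\mathbb F_q^S$. Call $z\in\mathbb F_q$ *exceptional* if there is a set $A_z\subseteq S$ of size at least $k+\gamma n$ on which $u_0+zu_1$ agrees with a codeword $f_z$, but $u_1$ agrees with no codeword. A bound on the number of exceptional $z$ is known as mutual correlated agreement. For arbitrary evaluation sets over prime fields, the known bound is $n^{O_\gamma(1)}$ [Jer]. For our sets it is linear in $n$.

**Corollary 13.** Put $\ell=\lceil4/\gamma\rceil$. If $q>\ell^2$ and $S$ is $(\ell,2^\ell,\gamma/4)$-generic, then at most $4n/\gamma+2\gamma^{-\ell-1}$ values of $z$ are exceptional.

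The proof uses ideas from [GG, JLR] and the pruning argument of [KRSW].

*Proof.* For each exceptional $z$, put $v_z=(1,z,f_z)\in\mathbb F_q^2\oplus\mathbb F_q[X]_{<k}$. Call vectors of the form $(0,0,f)$ *vertical*, and identify them with polynomials. The functional
$$\psi_\alpha(x_0,x_1,f)=f(\alpha)-x_0u_0(\alpha)-x_1u_1(\alpha)$$
vanishes on $v_z$ whenever $\alpha\in A_z$.

*The $v_z$ span a space of dimension less than $\ell$.* Suppose $\ell$ of them are independent. The vertical vectors in their span form a space $U$ of dimension $\ell-2$. Let $U_\alpha$ consist of the vertical vectors in the span of those among them with $\alpha\in A_z$. Then (1) gives
$$\ell(k+\gamma n)-2n\le(\ell-2)(k+\gamma n/4).$$
This is false, since $\ell\gamma\ge4$.

*Pencils.* A *pencil* is a space $\{(x_0,x_1,x_0g_0+x_1g_1):x_0,x_1\in\mathbb F_q\}$, where $g_0,g_1$ are codewords. Let $A$ be the set of points where both $g_0=u_0$ and $g_1=u_1$. Call the pencil *rich* if $|A|\ge k+\gamma n/2$.

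For the vectors $v_z$ in a given pencil, the sets $A_z\setminus A$ are nonempty and pairwise disjoint. So a pencil contains at most $n$ of the $v_z$, and at most $2/\gamma$ of them if it is not rich.

There are fewer than $\ell$ rich pencils. Otherwise, since $q>\ell^2$, some $z$ makes the codewords $g_0+zg_1$ of $\ell$ rich pencils distinct. Each agrees with $u_0+zu_1$ at $k+\gamma n/2$ or more points, which contradicts Lemma 11 with $L=\ell-1$. So rich pencils contain at most $4n/\gamma$ of the $v_z$ in total.

*The remaining values.* Intersect the span of all the $v_z$ successively with the kernels of $\psi_{\alpha_1},\dots,\psi_{\alpha_\ell}$, for independent uniform $\alpha_i\in S$. Fix an exceptional $z$. Any nonzero vertical vector has $\psi_\alpha\neq0$ for at least $\gamma n$ points $\alpha\in A_z$. So at each step, with probability at least $\gamma$, we keep $v_z$ and also lower the dimension if a nonzero vertical vector remains.

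Thus, with probability at least $\gamma^\ell$, the final space contains $v_z$ and no nonzero vertical vector. Such a space lies in a pencil, so it contains at most $2/\gamma$ of those $v_z$ that lie in no rich pencil. Taking expectations shows that there are at most $2\gamma^{-\ell-1}$ such $v_z$. ∎

## 6. The constant in the field size

In Theorem 1 the required ratio $q/n$ does not depend on $\varepsilon$. It must, however, grow with $L$.

**Proposition 14.** Put $m=2^{L+1}$, and fix $0<\delta<1$ and $0<\varepsilon<\delta/m$. Let $n$ be large, and let $p\equiv1\pmod m$ be a prime with $n\le p\le(1-\delta)\frac{L+1}2n$. For $k=(p-1)/m+1$, no length-$n$ code $\mathrm{RS}(S,k)$ over $\mathbb F_p$ is $\big(\frac L{L+1}(1-R-\varepsilon),L\big)$ average-radius list-decodable.

*Proof.* Let $\zeta\in\mathbb F_p$ have order $m$. For $x\in\mathbb F_p$ and $0\le i\le L$, put
$$f_i=\zeta^{-2^i}(X+x)^{k-1}+\zeta^{2^i}.$$
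For $i<j$, the polynomials $f_i$ and $f_j$ agree exactly where $(X+x)^{k-1}=\zeta^{2^i+2^j}$. These are $\binom{L+1}2$ disjoint sets, each of size $k-1$. By averaging over $x$, we can make $S$ contain at least
$$\frac np\binom{L+1}2(k-1)\ge(1+\delta)L(k-1)>L(k+\varepsilon n)$$
of their points. Let $y$ take the common value at these points, and agree with $f_0$ elsewhere. The total agreement of $y$ with $f_0,\dots,f_L$ exceeds $n+L(k+\varepsilon n)$, as required. ∎

So over prime fields, the least ratio $q/n$ that works for every fixed $\varepsilon$ lies between $(L+1)/2$ and $2^{L+1}$. We leave open its exact value, and the construction of explicit codes over linear-size fields of small characteristic.

## References

* **[AGG1]** O. Alrabiah, R. Goyal, V. Guruswami. Combinatorial limitations of list-decoding Reed–Solomon codes. arXiv:2611.07607.
* **[AGG2]** O. Alrabiah, R. Goyal, V. Guruswami. Companion paper to [AGG1] on explicit Reed–Solomon codes. ECCC, 2026. Parameters as quoted in [CGGGRZ, §1.1].
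* **[AGGLZ]** O. Alrabiah, Z. Guo, V. Guruswami, R. Li, Z. Zhang. Random Reed–Solomon codes achieve list-decoding capacity with linear-sized alphabets. *Advances in Combinatorics* 2025:8.
* **[BCDZ]** J. Brakensiek, Y. Chen, M. Dhar, Z. Zhang. Combinatorial bounds for list recovery via discrete Brascamp–Lieb inequalities. STOC 2026; arXiv:2510.13775.
* **[BCPZZ]** J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed–Solomon codes up to capacity. arXiv:2609.08005.
* **[BGM]** J. Brakensiek, S. Gopi, V. Makam. Generic Reed–Solomon codes achieve list-decoding capacity. STOC 2023.
* **[CGGGRZ]** A. Chatterjee, S. Ghosh, Z. Guo, R. Gurjar, R. Raj, Z. Zhang. Deterministic constructions of Reed–Solomon codes beyond the Johnson bound. arXiv:2610.31922.
* **[CZ]** Y. Chen, Z. Zhang. Explicit folded Reed–Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. STOC 2025.
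* **[Dem]** J.-P. Demailly. Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture. *Pure Appl. Math. Q.* 7 (2011).
* **[FW]** G. Faltings, G. Wüstholz. Diophantine approximations on projective spaces. *Invent. Math.* 116 (1994).
* **[GG]** R. Goyal, V. Guruswami. Optimal proximity gaps for subspace-design codes and (random) Reed–Solomon codes. Preprint, 2025.
* **[GK]** V. Guruswami, S. Kopparty. Explicit subspace designs. *Combinatorica* 36 (2016).
* **[HKS]** P. Harsha, M. Kumar, R. Saptharishi. Reed–Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610.
* **[Hoe]** W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58 (1963).
* **[Jer]** F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes. arXiv:2609.05870.
* **[JLR]** F. G. Jeronimo, L. Liu, P. Rajpal. Optimal proximity gap for folded Reed–Solomon codes via subspace designs. arXiv:2601.10047.
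* **[Kop]** S. Kopparty. List-decoding multiplicity codes. *Theory of Computing* 11 (2015).
* **[KRSW]** S. Kopparty, N. Ron-Zewi, S. Saraf, M. Wootters. Improved decoding of folded Reed–Solomon and multiplicity codes. FOCS 2018.
* **[MS]** T. Mulders, A. Storjohann. On lattice reduction for polynomial matrices. *J. Symbolic Comput.* 35 (2003).
* **[ST]** C. Shangguan, I. Tamo. Combinatorial list-decoding of Reed–Solomon codes beyond the Johnson radius. STOC 2020.
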